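# Sharp $L^p$ bounds for Laplace eigenfunctions on compact symmetric spaces: the even multiplicity case

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider irreducible compact symmetric spaces with even root multiplicities, a class containing all compact simple Lie groups. For such a space, of dimension $d$ and of any rank $r\ge2$, we determine for every $p\geq 2$ the growth exponent of the $L^p$ norms of Laplace eigenfunctions. The critical index is $2(d+r)/(d+r-4)$. We also prove, for simple groups, a conjecture of Zhang on eigenfunctions which are class functions. The proofs use the differential shift operator to transfer estimates from a maximal torus.

## 1. Introduction

Let $\mathfrak a$ be a Euclidean space of dimension $r\ge2$, identified with its dual. Let $P\subset\mathfrak a$ be a lattice on which the inner product is integer valued, and let $T$ be the torus with characters $e^{i\lambda}$, $\lambda\in P$. For $N\ge1$ set
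$$\mathcal S=\{\lambda\in P:|\lambda|=N\},\qquad q=\frac{2(r+1)}{r-1}.$$
The nonconstant Laplace eigenfunctions on $T$ are the trigonometric polynomials with spectrum in one of the sets $\mathcal S$. Decoupling and periodicity give the following bound [BD, Theorem 2.2].

**Theorem 1.1** (Bourgain–Demeter). *If $v$ has spectrum in $\mathcal S$, then $\|v\|_{L^q(T)}\le C_\varepsilon N^\varepsilon\|v\|_{L^2(T)}$ for every $\varepsilon>0$.*

In this paper we replace $T$ by a simply connected irreducible compact symmetric space $M$ of dimension $d$ and rank $r\ge2$, all of whose root multiplicities are even. These spaces are (see [OP, Appendix C]):

(a) the simply connected compact simple Lie groups of rank at least 2, with multiplicity 2;

(b) $\mathrm{SU}(2l)/\mathrm{Sp}(l)$ for $l\ge3$, with multiplicity 4;

(c) $E_6/F_4$, with multiplicity 8.

Define
$$p_c=\frac{2(d+r)}{d+r-4},\qquad \gamma(p)=\begin{cases}\frac{d-r}2\left(\frac12-\frac1p\right),&2\le p\le p_c,\\[3pt] \frac{d-2}2-\frac dp,&p_c\le p\le\infty.\end{cases}$$

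**Theorem 1.2** (Main theorem). *Let $-\Delta f=\Lambda^2f$ on $M$, with $\Lambda\ge1$. Then for $2\le p\le\infty$ and $\varepsilon>0$,*
$$\|f\|_p\le C_\varepsilon\Lambda^{\gamma(p)+\varepsilon}\|f\|_2 .$$
*If $r\ge5$ and $p>p_c$, one may take $\varepsilon=0$. For no $p$ can $\gamma(p)$ be lowered.*

For example, $p_c=18/7$ for $\mathrm{SU}(4)$ and $p_c=128/63$ for $E_8$.

**Theorem 1.3** (Class functions). *Suppose in addition that $M$ is a group and $f$ is a class function. Then for $\frac{2d}{d-2}\le p\le\infty$,*
$$\|f\|_p\le C_\varepsilon\Lambda^{\frac{d-2}2-\frac dp+\varepsilon}\|f\|_2 .$$
*If $r\ge5$ and $p>\frac{2d}{d-2}$, one may take $\varepsilon=0$.*

The upper bounds pass to finite quotients of $M$ by pullback.

Sogge [So] found the eigenfunction bounds which are optimal on spheres. The exponent $\frac{d-2}2-\frac dp$ is the one in Bourgain's conjecture for tori [B1]. Zhang [Z1] obtained it on compact symmetric spaces of rank $r\ge5$ for $p>2+\frac8{r-4}$. In [Z2, Theorems 1.6 and 1.7] he enlarged this range on semisimple groups, allowing $r=4$ with an $\varepsilon$-loss. All these thresholds exceed $2+\frac4r$, whereas $p_c-2$ is of order $r^{-2}$. Zhang also noted that Gaussian beams rule out the range $p>\frac{2d}{d-2}$ for general eigenfunctions, and he conjectured it for class functions [Z2, Conjecture 1.8]. Theorem 1.3 is that conjecture for simple groups.

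For joint eigenfunctions of all invariant operators with regular spectral parameter, the sharp exponents are due to Marshall [Ma]; see also [HHH]. No regularity is assumed here. We do not treat odd multiplicities or reducible spaces, and we do not remove $\varepsilon$ for $p\le p_c$.

The proof rests on the idea of Ólafsson and Pasquale [OP]: in even multiplicity, one differential operator, independent of the spectral parameter, produces all spherical functions from sums of exponentials. As in [BOP], this gives a Huygens principle. It allows us to cut a spectral multiplier along the walls of $T$ while controlling both the multiplier and its kernel on $M$. The main new step, Theorem 4.1(c), transfers Theorem 1.1 to the resulting pieces by wave packets attached to maximal flats. A dichotomy for lattice points on spheres (Proposition 6.3) then handles all ranks at once.

Decompositions along the walls appear in [Ma, Z2]. Our wave packets are modelled on [SSS], and our count of flats through two points on the two-ends argument of [Wo]. For counting lattice points by slicing and by the geometry of numbers, see [BR, GM, ZZ].

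## 2. Preliminaries

Our reference for the structure theory is [He]. Write $M=U/K$ with $U$ simply connected and base point $o$, and let $\mathfrak u=\mathfrak k\oplus\mathfrak p$. We write $uX$ for $\mathrm{Ad}(u)X$. Let $\mathfrak a\subset\mathfrak p$ be maximal abelian, with root system $\Sigma$ and Weyl group $W$. The system $\Sigma$ is reduced and irreducible, and its multiplicities have a common even value $m$. Set
$$n=\tfrac m2|\Sigma^+|=\tfrac{d-r}2,\qquad \lambda_\alpha=\frac{\langle\lambda,\alpha\rangle}{\langle\alpha,\alpha\rangle},\qquad \varpi(\lambda)=\prod_{\alpha>0}\lambda_\alpha^{m/2},\qquad J(H)=\prod_{\alpha>0}\sin^{m/2}\alpha(H).$$
From now on $P=\{\lambda:\lambda_\alpha\in\mathbb Z\text{ for all }\alpha\}$. We rescale the metric so that $\langle P,P\rangle\subset\mathbb Z$. Note that $2\Sigma\subset P$.

For each $x\in M$ fix $u_x\in U$ with $u_xo=x$, and identify $T_xM$ with $\mathfrak p_x=u_x\mathfrak p$. Every $y\in M$ can be written
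$$y=u_xk\exp(H)o,\qquad k\in K,$$
with a unique $H=\Theta(x,y)$ in the closed alcove, which is a fundamental domain for $W$ on $T$. The map $\Theta$ is Lipschitz. The volume density in these coordinates is a multiple of $J^2$; in the polar coordinates of $\mathfrak p$ it is a multiple of $\varpi^2$. We call the numbers $|\sin\alpha(H)|$ the *gaps* of $H$. If they are nonzero, then $\mathfrak a_{x,y}:=\mathfrak p_x\cap\mathfrak p_y$ equals $u_xk\mathfrak a$. We shall also use the standard inequality
$$|k\mu-\lambda|\ge\operatorname{dist}(\mu,W\lambda)\qquad(k\in K,\ \lambda,\mu\in\mathfrak a).\tag{2.1}$$

Let $\rho=\frac m2\sum_{\alpha>0}\alpha$. The irreducible subspaces of $L^2(M)$ are indexed by $\lambda\in\rho+P^+$, and $-\Delta$ acts on them by $|\lambda|^2-|\rho|^2$. The corresponding projector $\Pi_\lambda$ has kernel $Z_\lambda(\Theta(x,y))$, where $Z_\lambda$ is the spherical function multiplied by the dimension. We put $Z_{w\lambda}=Z_\lambda$, and $Z_\lambda=0$ for the remaining $\lambda\in P$. Throughout, $N^2=\Lambda^2+|\rho|^2$ is large.

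We write $x\lessapprox y$ if $x\le C_\varepsilon N^{C\varepsilon}y$ for every $\varepsilon>0$, with $C$ depending only on $M$. A quantity is *negligible* if it is $O(N^{-L})$ for every $L$.

**Lemma 2.1.** *Suppose the gaps of $\Theta(x,y)$ are at least $\sigma$.*

(a) *For $X\in\mathfrak p_x$ we have $\operatorname{dist}(X,\mathfrak a_{x,y})\le\sigma^{-1}\operatorname{dist}(X,\mathfrak p_y)$.*

(b) *The gradient of $\lambda(\Theta(x,\cdot))$ at $y$ is $u_xk\lambda$. The derivatives of $\Theta(x,\cdot)$ of order $j\ge1$ are $O(\sigma^{1-j})$. When $y$ moves at unit speed, $k$ can be chosen to move at speed $O(1/\sigma)$.*

*Proof.* Take $x=o$. The element $\exp H$ fixes $\mathfrak a$ and rotates the root space $\mathfrak p_\alpha$ towards $\mathfrak k_\alpha$ by the angle $\alpha(H)$. This gives (a). It also shows that along the Killing field of $X\in\mathfrak u$, the velocity of $H$ is $(k^{-1}X)_{\mathfrak a}$. The velocity of $k$ is a sum of smooth functions of $(k,H)$, each divided by one factor $\sin\alpha(H)$. Thus every further differentiation costs at most $1/\sigma$. □

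**Lemma 2.2.** *Let $\Xi>0$, and let $\mu^0\in\mathfrak a$ satisfy $|\mu^0_\alpha|\ge\Xi$ for all $\alpha$. Let $\mathfrak a'\subset\mathfrak p$ be maximal abelian.*

(a) *If $\operatorname{dist}(b\mu,\mathfrak a')\le\Xi$ for some $b\in K$ and some $\mu\in\mathfrak a$ with $|\mu^0_\alpha|\lesssim|\mu_\alpha|+\Xi$ for all $\alpha$, then $\operatorname{dist}(b\mu^0,\mathfrak a')\lesssim\Xi$.*

(b) *The set $\{b\in K:\operatorname{dist}(b\mu^0,\mathfrak a')\le C\Xi\}$ has measure $O(\Xi^{2n}\varpi(\mu^0)^{-2})$.*

*Proof.* We may take $\mathfrak a'=\mathfrak a$. Fix a regular $H_0\in\mathfrak a$. Then
$$\operatorname{dist}(b\mu,\mathfrak a)^2\approx|[\mu,b^{-1}H_0]|^2\approx\sum_{\alpha>0}\mu_\alpha^2\,|(b^{-1}H_0)_{\mathfrak p_\alpha}|^2,$$
which gives (a). For (b), let $b$ lie in the given set and let $|\mu-\mu^0|\le c\Xi$, with $c$ small. By (2.1), $b\mu$ is within $O(\Xi)$ of $W\mu^0$. Polar coordinates show that the measure in question, multiplied by $\Xi^r\varpi(\mu^0)^2$, is $O(\Xi^d)$. □

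## 3. The shift operator and Huygens' principle

**Proposition 3.1.** *There is a polynomial $a(H,\lambda)$ in $\lambda$ and the functions $\cot\alpha(H)$, of total degree at most $n$, such that*
$$J(H)Z_\lambda(H)=\sum_{w\in W}a(H,w\lambda)e^{iw\lambda(H)}\qquad(\lambda\in P).\tag{3.1}$$
*Suppose that $\Xi\geq1$, that the gaps of $H$ are at least $1/\Xi$, and that $|\mu^0_\alpha|\ge\Xi$ for all $\alpha$. Write $a=\sum_Ia_I(H)\lambda^I$ in the coordinates $\lambda_i=\lambda_{\alpha_i}$, where the $\alpha_i$ are the simple roots of the chamber of $\mu^0$. Then*
$$\sum_I|a_I(H)|\,(\mu^0)^I\lesssim|\varpi(\mu^0)|.\tag{3.2}$$

*Proof.* Let $D_+$ be the $W$-invariant shift operator from multiplicity $0$ to multiplicity $m$. By [OP, Theorem 5.1], in the compact form [BOP, Theorem 2.9 and Corollary 2.10], $Z_\lambda(H)$ is a fixed multiple of $D_+\sum_we^{w\lambda}$ evaluated at $iH$, for every $\lambda\in P$. Put $\delta=\prod_{\alpha>0}(e^\alpha-e^{-\alpha})$. Then (3.1) holds with $a$ a constant multiple of $\delta^{m/2}e^{-\lambda}D_+e^\lambda$, evaluated at $iH$.

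By [OP, §4], $D_+$ is a product of $m/2$ factors. Each factor is $\delta^{-1}$ times a polynomial of degree $|\Sigma^+|$ in the Cherednik operators, with the group elements moved to the right and then replaced by $1$. Give degree one to derivatives and to the functions $\coth\alpha$. Cherednik operators then have degree one. Since $\coth'=1-\coth^2$, the degree is subadditive, and conjugation by powers of $\delta$ does not increase it. Hence $a$ has total degree at most $n$.

For (3.2) we may assume, by $W$-invariance, that $\mu^0$ is dominant. We claim that *the degree of $a$ in any subset of the variables $\lambda_i$ is at most that of $\varpi$*. By [OP, §4 and Appendix A], on the positive chamber $\delta^{m/2}e^{-\lambda}D_+e^\lambda$ is a constant multiple of
$$\prod_{\alpha>0}\prod_{j=0}^{m/2-1}(\lambda_\alpha-j)\ \sum_\nu b_\nu(\lambda)e^{-\nu}.$$
Here $b_0=1$, and $\langle\nu-2\lambda,\nu\rangle b_\nu$ is a combination, with constant coefficients, of earlier $b_{\nu'}$. On a line $\lambda'+t\lambda''$ with $\lambda'$ generic, each $b_\nu$ is therefore bounded as $t\to\infty$. Taking $\lambda''$ supported on the given subset of coordinates proves the claim.

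Order the coordinates so that $\mu^0_1\ge\dots\ge\mu^0_r$, and put $\mu^0_{r+1}=\Xi$. Since $|a_I|\lesssim\Xi^{n-|I|}$,
$$|a_I|(\mu^0)^I\lesssim\Xi^n\prod_{j=1}^r(\mu^0_j/\mu^0_{j+1})^{I_1+\dots+I_j}.$$
By the claim, $I_1+\dots+I_j$ is at most the degree of $\varpi$ in $\lambda_1,\dots,\lambda_j$. With these degrees as exponents, the right side is comparable to $\varpi(\mu^0)$. □

Fix a radial $\beta\in C_c^\infty(\mathfrak a)$ equal to $1$ on the unit ball. For $\theta\in T$ define
$$\mathcal C(\theta)=\sum_{\lambda\in\rho+P^+}\beta(\lambda/N)\,c_\lambda(\theta)\,\Pi_\lambda,\qquad c_\lambda(\theta)=\sum_{w\in W}e^{-iw\lambda(\theta)}.$$
These operators are uniformly bounded on $L^2(M)$. By (3.1), the kernel of $\mathcal C(\theta)$ is
$$C_\theta(x,y)=J(H)^{-1}\sum_{w\in W}\sum_{\lambda\in P}\beta(\lambda/N)\,a(H,\lambda)\,e^{i\lambda(H-w\theta)},\qquad H=\Theta(x,y).\tag{3.3}$$
The inner sum runs over the whole lattice and has a smooth symbol. This is where even multiplicities are essential. Put
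$$A(H)=\prod_{\alpha>0}\big(|\sin\alpha(H)|+1/N\big)^{-m/2}.$$
This function is $W$-invariant and satisfies
$$A(H)\lesssim A(\theta)(1+N|H-\theta|)^n,\tag{3.4}$$
where $|\cdot|$ is the distance to $0$ in $T$.

**Lemma 3.2** (Huygens' principle). *For every $L$,*
$$|C_\theta(x,y)|\lesssim N^{n+r}A(\theta)\sum_{w\in W}\big(1+N|\Theta(x,y)-w\theta|\big)^{-L}.$$

*Proof.* The right side of (3.3) is entire in $H$. Fix a regular $H_0$. For each real $H$ there is a circle $|\zeta|=t/N$, with $1\le t\le C$, on which
$$|\sin\alpha(H+\zeta H_0)|\gtrsim|\sin\alpha(H)|+1/N\qquad\text{for all }\alpha,$$
because only boundedly many zeros have to be avoided. On this circle, $\beta(\lambda/N)a(H+\zeta H_0,\lambda)e^{i\zeta\lambda(H_0)}$ is $N^n$ times a bump function of $\lambda/N$ with uniformly bounded derivatives. Apply Poisson summation, the mean value property in $\zeta$, and (3.4). □

## 4. Decomposition along the walls

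Let $\phi$ be even and smooth, with $1_{[-1,1]}\le\phi\le1_{[-2,2]}$. For powers of two $h\in[1/N,1]$ put
$$\psi_h(x)=\phi(h^{-1}\sin x)-\phi(2h^{-1}\sin x),$$
omitting the second term for the smallest $h$. Then $\sum_h\psi_h=1$, and the Fourier coefficients of $\psi_h$ are $O(h(1+h|j|)^{-2})$. For $\mathbf h=(h_\alpha)_{\alpha>0}$ set
$$\chi_{\mathbf h}(\theta)=\prod_{\alpha>0}\psi_{h_\alpha}(\alpha(\theta)),\qquad A_{\mathbf h}=\prod_{\alpha>0}h_\alpha^{-m/2}.$$
The number of indices $\mathbf h$ is $\lessapprox1$. We have $\|\hat\chi_{\mathbf h}\|_{\ell^1}\lesssim1$, and $A(\theta)\approx A_{\mathbf h}$ on the support of $\chi_{\mathbf h}$.

Choose positive roots $\gamma_1,\dots,\gamma_r$ successively, with $\gamma_j$ minimizing $h_\alpha$ among the roots outside the span of $\gamma_1,\dots,\gamma_{j-1}$. Put
$$s_j=h_{\gamma_j},\qquad s_{r+1}=1,\qquad t_j=s_j/s_{j+1}\le1,\qquad n_j=\tfrac m2\,|\Sigma^+\cap\operatorname{span}(\gamma_1,\dots,\gamma_j)|.$$
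Then $n_1=m/2$, $n_r=n$, and
$$A_{\mathbf h}\le\prod_{j=1}^rt_j^{-n_j},\qquad X_{\mathbf h}:=\prod_{j=1}^r(s_j/s_1)^{1/2}=\prod_{j=1}^rt_j^{-(r-j)/2}.\tag{4.1}$$
Moreover, with $n_0=0$,
$$n-n_j\ge\tfrac m2\cdot\tfrac{(r-j)(r+j+1)}2\qquad(0\le j\le r).\tag{4.2}$$
Indeed, the span of $\gamma_1,\dots,\gamma_j$ is conjugate to the span of $j$ simple roots. The sum of the simple roots along a path in the Dynkin diagram is a root, and $\binom{r+1}2-\binom{j+1}2$ paths have an endpoint outside these $j$ nodes.

By an $(R_1,\dots,R_r)$-*box* we mean a translate of $\{\sum x_j\gamma_j:|x_j|\le R_j\}$. For $\mathcal S'\subset\mathcal S$ define
$$\mathfrak c=\mathfrak c(\mathbf h,\mathcal S')=s_1\cdots s_r\,\max_Q\#(\mathcal S'\cap Q),$$
where $Q$ runs over the $(1/s_1,\dots,1/s_r)$-boxes. Let $\kappa$ be the average over $W$ of $\chi_{\mathbf h}\sum_{\lambda\in\mathcal S'}e^{i\lambda}$, and put
$$\mathcal M=\mathcal M(\mathbf h,\mathcal S')=\sum_{\lambda\in\rho+P^+}\beta(\lambda/N)^2\,\hat\kappa(\lambda)\,\Pi_\lambda.$$
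This operator is additive in $\mathcal S'$, and $\sum_{\mathbf h}\mathcal M(\mathbf h,\mathcal S)$ is the projector onto the eigenspace of $\Lambda^2$.

**Theorem 4.1** (Transference). *The following estimates hold:*

(a) $\|\mathcal M\|_{2\to2}\lesssim\mathfrak c$;

(b) $\|\mathcal M\|_{1\to\infty}\lesssim N^nA_{\mathbf h}\,\#\mathcal S'$;

(c) $\|\mathcal M\|_{q'\to q}\lessapprox X_{\mathbf h}^{2/q}(N^nA_{\mathbf h})^{1-2/q}$.

*Proof of (a) and (b).* The Fourier coefficient of $\prod_j\psi_{s_j}(\gamma_j(\theta))$ at $\sum2x_j\gamma_j$ is $O(\prod s_j(1+s_j|x_j|)^{-2})$. The other factors of $\chi_{\mathbf h}$ have coefficients bounded in $\ell^1$. Covering $\mathfrak a$ by boxes gives $|\hat\kappa|\lesssim\mathfrak c$, which is (a).

Next, $\mathcal M=|W|^{-1}\int\kappa(\theta)\mathcal C(\theta)\,d\theta$ if $\mathcal C$ is formed with $\beta^2$ in place of $\beta$. Since $|\kappa|\lesssim\#\mathcal S'$, Lemma 3.2 gives (b). □

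## 5. Wave packets

This section proves Theorem 4.1(c). Fix $\varepsilon>0$ and set
$$E=N^\varepsilon,\qquad\sigma=s_1/E^2.$$
Let $\chi'(\theta)=\sigma^{-r}\chi_0(\theta/\sigma)$ be a probability density on $T$, where $\chi_0\ge0$ is a fixed bump function supported in the open positive chamber. Let $B$ be the $Cs_1/E$-neighborhood of $W\operatorname{supp}\chi_{\mathbf h}$, with $C$ a large constant. Then $|B|\lesssim s_1\cdots s_r$, and $A(\theta)\approx A_{\mathbf h}$ on $B$.

**Lemma 5.1.** *There is a function $\kappa'$ on $T$, with $\|\kappa'\|_\infty\lesssim N^r$, such that convolution by $\kappa'$ has norm $\lessapprox1$ from $L^{q'}(T)$ to $L^q(T)$ and*
$$\langle\mathcal Mf,g\rangle=\int_T\int_B\kappa'(\theta-\theta')\chi'(\theta')\,\langle\mathcal C(\theta)f,\mathcal C(\theta')g\rangle\,d\theta\,d\theta'\tag{5.1}$$
*up to a negligible multiple of $\|f\|_1\|g\|_1$.*

*Proof.* For any $W$-invariant $\kappa'$, the integral over $T\times T$ corresponds to the multiplier $\beta(\lambda/N)^2\hat\kappa'(\lambda)\nu(\lambda)$, where $\nu(\lambda)=\int\chi'|c_\lambda|^2$. We have $\nu(\lambda)=\nu_0(\sigma\lambda)$, with $\nu_0(\lambda)=\int\chi_0|c_\lambda|^2\le|W|^2$.

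We claim that $\inf\nu_0>0$. Given a sequence of parameters $\lambda$, pass to a subsequence along which each difference $w\lambda-w'\lambda$ converges or tends to infinity. Group the $w$ into classes with convergent differences. Cross terms between classes tend to zero by the Riemann–Lebesgue lemma. Each class contributes in the limit $\int\chi_0|S|^2$, where $S$ is an exponential sum with $S(0)\ne0$. This is positive, and the claim follows.

Put
$$\nu_*=|W|^{-2}\sum_{0\le j<E}(1-\nu/|W|^2)^j,\qquad\hat\kappa'=\hat\kappa\,\nu_*.$$
Then $\nu_*$ is bounded and $\nu\nu_*=1+O(e^{-cE})$. Also $\nu_*$ is the Fourier transform of a measure supported in a ball of radius $O(E\sigma)$. So only $\theta\in B$ contributes, and (5.1) follows.

Finally, expand $\chi_{\mathbf h}$ in its Fourier series. This writes $\hat\kappa'$ as a combination, with coefficients bounded in $\ell^1$, of bounded multipliers supported on translates of $\mathcal S$. Theorem 1.1 and duality give the convolution bound. □

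**Proposition 5.2.** *There is a family of linear functionals $V_F$, indexed by a measure space, with the following properties.*

(a) *We have $\int|V_Fv|^2dF\le\|v\|_2^2$. For $v=\mathcal C(\theta)f$ and $v'=\mathcal C(\theta')g$, the equality $\langle v,v'\rangle=\int V_Fv\,\overline{V_Fv'}\,dF$ holds up to a negligible multiple of $\|f\|_1\|g\|_1$.*

(b) *For all $x,y\in M$,*
$$\int\Big(\int_B|V_FC_\theta(x,\cdot)|\,d\theta\Big)\Big(\int_T\chi'(\theta')|V_FC_{\theta'}(y,\cdot)|\,d\theta'\Big)dF\lessapprox N^nA_{\mathbf h}.$$

*Proof of Theorem 4.1(c), assuming Proposition 5.2.* Put
$$f_F(\theta)=1_B(\theta)V_F\mathcal C(\theta)f,\qquad g_F(\theta')=\chi'(\theta')V_F\mathcal C(\theta')g.$$
Lemma 5.1 and (a) give, up to a negligible error,
$$|\langle\mathcal Mf,g\rangle|\lessapprox\int\|f_F\|_{q'}\|g_F\|_{q'}\,dF.$$
Consider the bilinear map $(f,g)\mapsto f_F\otimes g_F$, from $L^u(M)\times L^u(M)$ to $L^1(dF;L^u(T\times T))$. For $u=2$ its norm is $\lesssim|B|^{1/2}\sigma^{-r/2}\lessapprox X_{\mathbf h}$, by (a) and the Cauchy–Schwarz inequality. For $u=1$ its norm is $\lessapprox N^nA_{\mathbf h}$, by (b). Bilinear complex interpolation at $u=q'$ completes the proof. □

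It remains to prove Proposition 5.2. Suppose first that $\sigma<E^2/N$. Let $F$ run over $M$ and put $V_Fv=v(F)$. Then (a) is trivial. By Lemma 3.2, the first inner integral in (b) is $O(N^nA_{\mathbf h})$. The same lemma gives $\|C_{\theta'}(y,\cdot)\|_1\lesssim(1+N\sigma)^d\lessapprox1$ on the support of $\chi'$. This proves (b).

From now on $\sigma\ge E^2/N$. Set
$$\ell=(\sigma/N)^{1/2},\qquad\Xi=E/\ell,\qquad\text{so that}\quad E/N\le\ell\le\sigma/E,\quad1/\sigma\le\Xi\le N.$$

**The functionals.** Take a maximal $\ell$-separated set of points $z\in M$. Choose a partition $\sum\eta_z^2=1$, with $\eta_z$ supported in the ball of radius $2\ell$ about $z$ and smooth at scale $\ell$. For $Y\in\mathfrak p$ near $0$ put
$$v_z(Y)=(\eta_zv)(u_z\exp(Y)o)\,\jmath(Y)^{1/2},$$
where $\jmath$ is the Jacobian of the exponential map. Then $\langle v,v'\rangle=\sum_z\langle v_z,v'_z\rangle_{L^2(\mathfrak p)}$.

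On $\mathfrak a$ take a dyadic partition $\sum_{\mathbf N}\beta_{\mathbf N}^2=1$. Here $\mathbf N=(N_\alpha)$ with $N_\alpha\in\{\Xi,2\Xi,4\Xi,\dots\}$. Each $\beta_{\mathbf N}$ is a product of bump functions of $\mu_\alpha/N_\alpha$, supported where $|\mu_\alpha|+\Xi\approx N_\alpha$. For each nonzero $\beta_{\mathbf N}$ choose $\mu^0$ with $|\mu^0_\alpha|\approx N_\alpha$ and $|\mu^0_\alpha|\ge\Xi$ for all $\alpha$. Write $\varpi_0=|\varpi(\mu^0)|$.

For $F=(z,\mathbf N,b,\zeta)$, with $b\in K$ and $\zeta\in\mathfrak a$, define
$$V_Fv=\int_{\mathfrak a}\hat v_z(b\mu)\,\varpi(\mu)\beta_{\mathbf N}(\mu)\,e^{i\mu(\zeta)}\,d\mu=\int_{\mathfrak p}v_z(bY)\,\Phi_{\mathbf N}(\zeta-Y_{\mathfrak a})\,dY.\tag{5.2}$$
The function $\Phi_{\mathbf N}$ is a convolution of measures on the root lines, so $\|\Phi_{\mathbf N}\|_1\lesssim\varpi_0$.

With $db\,d\zeta$ suitably normalized, Plancherel's theorem in polar coordinates gives $\langle v,v'\rangle=\int V_Fv\,\overline{V_Fv'}\,dF$. For $v=\mathcal C(\theta)f$ we have $\|v_z\|_{H^j}\lesssim N^{j+d}\|f\|_1$ for all $j$. So we may discard those $\mathbf N$ for which some $N_\alpha>EN$, with a negligible error. This proves (a). The number of remaining $\mathbf N$ is $\lessapprox1$, and for them $|\mu^0|\lesssim EN$.

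**Lemma 5.3.** *Suppose the gaps of $H=\Theta(x,z)$ are $\gtrsim\sigma$. Put $G(b,\zeta)=\int_T|V_FC_\theta(x,\cdot)|\,d\theta$. Then*
$$\sup_\zeta G(b,\zeta)\lesssim\frac{\varpi_0^2\,\ell^{2n}}{|J(H)|},\qquad\int_{\mathfrak a}G(b,\zeta)\,d\zeta\lesssim\frac{\varpi_0^2\,\ell^{d}}{|J(H)|}.$$
*Both quantities are negligible unless $\operatorname{dist}(u_zb\mu^0,\mathfrak a_{x,z})\lesssim\Xi$.*

*Proof.* Let $v$ be the term of (3.3) with given $w$ and $\lambda$. By Lemma 2.1(b) and the equality $N\ell^2=\sigma$, the function $v_z$ is $e^{i\langle\xi_\lambda,Y\rangle}$ times an amplitude whose derivatives of order $j$ are $O(N^C\ell^{-j})$. Here $\xi_\lambda$ lies in $u_z^{-1}\mathfrak a_{x,z}$ and is $K$-conjugate to $\lambda$. Hence $\hat v_z$ and its derivatives are negligible at distance at least $\Xi$ from $\xi_\lambda$. By Lemma 2.2(a), this gives the last assertion.

By (2.1), it also shows that the terms with $\lambda\notin W\Omega$ are negligible, where $\Omega=\{\lambda:|\lambda_i|\le C\mu^0_i\}$ in the coordinates of Proposition 3.1. Let $\tilde\beta$ be a product bump function adapted to $\Omega$ and equal to $1$ there. We may thus insert the factor $1-\prod_w(1-\tilde\beta(w\lambda))$ in (3.3).

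Expand this factor. Each resulting term contains some $\tilde\beta(w\lambda)$. By (3.2), applied to $w^{-1}\mu^0$,
$$\Big\|\sum_\lambda\tilde\beta(w\lambda)\,a(H',\lambda)\,e^{-i\lambda(\theta)}\Big\|_{L^1(d\theta)}\lesssim\varpi_0$$
whenever $H'$ has gaps $\gtrsim\sigma$. The remaining factors are Fourier transforms of measures of bounded mass. So on the support of $\eta_z$, the modified kernel has $L^1(d\theta)$ norm $O(\varpi_0/|J(H)|)$. The second formula in (5.2) now gives both bounds. □

*Proof of Proposition 5.2(b).* Fix $\mathbf N$. By Lemma 3.2 and (5.2), a point $z$ contributes a negligible amount unless $\Theta(x,z)$ is within $O(\ell)$ of $B$ and $\Theta(y,z)$ is within $O(\ell)$ of $\operatorname{supp}\chi'$. For such $z$:

- $|J(\Theta(x,z))|\approx1/A_{\mathbf h}$, and the gaps of $\Theta(x,z)$ are $\gtrsim s_1$;
- the gaps of $\Theta(y,z)$ are $\approx\sigma$, and $\operatorname{dist}(y,z)\lesssim\sigma$;
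- consequently, the gaps of $\Theta(x,y)$ are $\gtrsim s_1$.

Lemmas 5.3 and 2.2(b), together with $\chi'\lesssim\sigma^{-r}$, bound the contribution of $z$ by a constant times
$$\frac{\Xi^{2n}}{\varpi_0^2}\cdot\varpi_0^2\,\ell^{2n}A_{\mathbf h}\cdot\sigma^{-r-n}\varpi_0^2\,\ell^d.\tag{5.3}$$
This contribution is negligible unless some vector $u_zb\mu^0$ is within $O(\Xi)$ of both $\mathfrak a_{x,z}$ and $\mathfrak a_{y,z}$. We count the points $z$ with this property.

Take $X_1\in\mathfrak a_{x,z}$ and $X_2\in\mathfrak a_{y,z}$ within $O(\Xi)$ of $u_zb\mu^0$. The difference $X_1-X_2$ lies in $\mathfrak p_z$, and $\operatorname{dist}(y,z)\lesssim\sigma$. So its distance from $\mathfrak p_y$ is $O(\sigma\Xi)$. Since $X_2\in\mathfrak p_y$, we get $\operatorname{dist}(X_1,\mathfrak p_y)\lesssim\sigma\Xi$. As $X_1\in\mathfrak p_x$, Lemma 2.1(a) shows that $X_1$, and hence $X_2$, is within $O(\Xi)$ of $\mathfrak a_{x,y}$.

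Write $z=u_yk\exp(H')o$ with $H'=\Theta(y,z)$. By (2.1), $X_2$ is within $O(\Xi)$ of $u_ykw\mu^0$ for some $w\in W$. Therefore
$$|H'|\lesssim\sigma,\qquad\operatorname{dist}(u_ykw\mu^0,\mathfrak a_{x,y})\lesssim\Xi.$$
These conditions persist when $z$ moves by $\ell/2$. Indeed, by Lemma 2.1(b), $kw\mu^0$ then moves by $O(EN\ell/\sigma)=O(\Xi)$. By Lemma 2.2(b), they define a subset of $M$ of volume $O(\sigma^d\Xi^{2n}\varpi_0^{-2})$. The number of points $z$ is thus $O(\ell^{-d}\sigma^d\Xi^{2n}\varpi_0^{-2})$.

Multiplying by (5.3) and using $d=2n+r$, we obtain
$$\sigma^n\,\Xi^{4n}\,\ell^{2n}A_{\mathbf h}=E^{4n}N^nA_{\mathbf h}.$$
Summation over $\mathbf N$ completes the proof. □

## 6. Lattice points in boxes

**Lemma 6.1.** *Every affine 2-plane contains $\lessapprox1$ points of $\mathcal S$. In particular, $\#\mathcal S\lessapprox N^{r-2}$.*

*Proof.* If the plane contains three points of $\mathcal S$, its lattice has a basis of vectors of length $O(N)$. Completing squares turns $|\lambda|^2=N^2$ into $x^2+Dy^2=k$, with positive integers $D$ and $k\le N^C$. The number of solutions is at most six times the number of divisors of $k$. For the second claim, fix $r-2$ coordinates. □

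**Lemma 6.2.** *Let $Q$ be an $(R_1,\dots,R_r)$-box with $R_1\ge\dots\ge R_r\ge1$. Then $\#(\mathcal S\cap Q)\lessapprox R_3\cdots R_r$. If $r\ge3$, then also*
$$\#(\mathcal S\cap Q)\lessapprox R_3\cdots R_{r-1}+R_1R_4\cdots R_r\Big(\frac{R_2R_3}{NR_r}\Big)^{1/3}.$$
*Empty products equal $1$.*

*Proof.* The first bound follows from Lemma 6.1. For the second, fix $\lambda_0\in\mathcal S\cap Q$. The differences $\nu=\lambda-\lambda_0=\sum x_j\gamma_j$, with $\lambda\in\mathcal S\cap Q$, satisfy $2\langle\nu,\lambda_0\rangle=-|\nu|^2$. So they lie in the convex body
$$\mathcal K=\{\nu:|x_j|\le2R_j\text{ for all }j,\ \ |\langle\nu,\lambda_0\rangle|\le CR_1^2\}.$$
Some $|\langle\gamma_j,\lambda_0\rangle|$ is $\gtrsim N$. Hence $\operatorname{vol}\mathcal K\lesssim R_1\cdots R_r\cdot R_1^2/(NR_r)$.

Let $w_1\le\dots\le w_r$ be the successive minima of the dual lattice of $P$ for the norm $\max_{\mathcal K}|\langle e,\cdot\rangle|$, attained at independent vectors $e_1,\dots,e_r$. Minkowski's second theorem and Mahler's inequality [Ca] give $w_1\cdots w_r\lesssim\operatorname{vol}\mathcal K$. Fixed multiples of the coordinates $x_j$ belong to the dual lattice, so $w_i\lesssim R_{r+1-i}$.

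Fixing the integers $\langle e_i,\nu\rangle$ for $i\le r-2$ and applying Lemma 6.1 gives
$$\#(\mathcal S\cap Q)\lessapprox\prod_{i\le r-2}(1+w_i).$$
If $w_1\le1$, this is $\lesssim R_3\cdots R_{r-1}$. Otherwise use $w_{r-2}^3\le w_{r-2}w_{r-1}w_r$ to bound it by a constant times
$$(w_1\cdots w_{r-3})^{2/3}(w_1\cdots w_r)^{1/3}\lesssim(R_4\cdots R_r)^{2/3}(\operatorname{vol}\mathcal K)^{1/3}.\qquad\square$$

**Proposition 6.3.** *For each $\mathbf h$, the set $\mathcal S$ can be split into $\lessapprox1$ subsets $\mathcal S'$ as follows. For each subset, $\mathfrak c=\mathfrak c(\mathbf h,\mathcal S')$ satisfies*
$$\mathfrak c^{\,n/2}A_{\mathbf h}\lessapprox1,\tag{6.1}$$
*and at least one of the following two bounds holds:*
$$\mathfrak c^{\,(n-1)/2}X_{\mathbf h}^{(r-1)/2}A_{\mathbf h}\lessapprox1,\tag{6.2}$$
$$\mathfrak c^{\,(n+r-2)/2}A_{\mathbf h}\,\#\mathcal S'\lessapprox1.\tag{6.3}$$

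*Proof.* We use (4.1) to bound each left side by a monomial in $t_1,\dots,t_r$, and check with (4.2) that all exponents are nonnegative.

Lemma 6.2 gives $\mathfrak c\lessapprox s_1s_2=t_1\prod_{j\ge2}t_j^2$. In (6.1) the exponents are then $n/2-n_1$ and $n-n_j$, which are nonnegative. If $r=2$, then (6.1) and Lemma 6.1 give (6.3) with $\mathcal S'=\mathcal S$.

Let $r\ge3$. For dyadic $\tau\in[t_1,1]$, let $\mathcal S'$ consist of those $\lambda\in\mathcal S$ with
$$\tau N/2<|\langle\lambda,\gamma_1\rangle|/|\gamma_1|\le\tau N,$$
the lower bound being omitted for $\tau=t_1$. Since $\tau N\ge1$, Lemma 6.1 gives $\#\mathcal S'\lessapprox\tau N^{r-2}$.

Consider two points of $\mathcal S'$ in one $(1/s_1,\dots,1/s_r)$-box. Their components orthogonal to $\gamma_1$ differ by $O(1/s_2)$. So the squares of their components along $\gamma_1$ differ by $O(N/s_2)$. Thus the points of $\mathcal S'$ in the box are covered by $O(1)$ boxes in which $1/s_1$ is replaced by $1/(\tau s_2)$. For $\tau=t_1$ this is trivially true. Lemma 6.2 gives
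$$\mathfrak c\lessapprox s_1s_2s_r+\frac{t_1}\tau\Big(\frac{s_2^2s_3^2s_r}N\Big)^{1/3}.$$

*Suppose the first term is the larger.* Then the exponents in (6.2) are as follows:

| Variable | Exponent | Lower bound |
|---|---|---|
| $t_1$ | $\frac{n-1}2-n_1-\frac{(r-1)^2}4$ | $\frac{3r-7}4$ |
| $t_j$, $2\le j<r$ | $n-1-n_j-\frac{(r-1)(r-j)}4$ | $\frac{(r-j)(r+2j+3)}4-1$ |
| $t_r$ | $\frac{n-3}2$ | $0$ |

So (6.2) holds.

*Suppose the second term is the larger.* Put $\omega=\frac12(n-5(r-2))$. By (4.2) and $n_1=m/2\ge1$,
$$\omega\ge\omega+1-n_1\ge\tfrac14(r-4)(r-5)\ge0,\tag{6.4}$$
since $r$ is an integer. We have $\frac12(n+r-2)=\omega+3(r-2)$. Use $\mathfrak c\lessapprox s_1s_2$ to the power $\omega$, and the second term to the power $3(r-2)$. Since $\tau(t_1/\tau)^{3(r-2)}\le t_1$, the left side of (6.3) is
$$\lessapprox t_1(s_1s_2)^\omega(s_2^2s_3^2s_r)^{r-2}A_{\mathbf h}.$$
The exponents are now:

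| Variable | Exponent |
|---|---|
| $t_1$ | $\omega+1-n_1$ |
| $t_2$ | $n-n_2-3(r-2)$ |
| $t_j$, $3\le j<r$ | $n-n_j-(r-2)$ |
| $t_r$ | $0$ |

They are nonnegative by (6.4) and (4.2), so (6.3) holds. □

In higher rank the losses can be removed for the pieces concentrated near central points.

**Proposition 6.4.** *If $r\ge5$, then $\#\mathcal S\lesssim N^{r-2}$. Moreover, there is $\delta_0>0$ such that, whenever $s_r\le N^{\delta_0-1}$, the bounds (6.1) and (6.3) hold for $\mathcal S'=\mathcal S$ with $\lesssim$ in place of $\lessapprox$.*

*Proof.* Take $\delta_0$ from Lemma A.1 in the appendix. Let $Q$ be a box with all $R_j\ge N^{1-\delta_0}$. By that lemma, $\#(\mathcal S\cap Q)$ is at most $C/N$ times the area of the part of the sphere $|\lambda|=N$ lying in a fixed dilate of $Q$. This gives the first claim.

That area is $O(NR_3\cdots R_r)$, by the coarea formula applied to planes parallel to $\gamma_1,\gamma_2$. It is also $O(R_1\cdots R_{r-1})$, by convexity. Hence $\mathfrak c\lesssim\min(s_1s_2,s_r/N)$, and (6.1) follows as before. The left side of (6.3) is
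$$\lesssim(s_1s_2)^{(n-r+2)/2}s_r^{r-2}A_{\mathbf h}.$$
Its exponents are $\omega+2(r-2)-n_1$ for $t_1$, then $n-n_j-(r-2)$ for $2\le j<r$, and $0$ for $t_r$. All are nonnegative. □

## 7. Conclusion of the proof of the main theorem

Put $\vartheta=1-2/p_c=2/(n+r)$. Note that $p_c<q$ and $2\gamma(p_c)=n\vartheta$. Interpolating Theorem 4.1(a) with (c), and then with (b), gives
$$\|\mathcal M\|_{p_c'\to p_c}\lessapprox\big(\mathfrak c^{\,(n-1)/2}X_{\mathbf h}^{(r-1)/2}N^nA_{\mathbf h}\big)^\vartheta,$$
$$\|\mathcal M\|_{p_c'\to p_c}\lesssim\big(\mathfrak c^{\,(n+r-2)/2}N^nA_{\mathbf h}\,\#\mathcal S'\big)^\vartheta.$$
Proposition 6.3 therefore yields
$$\|\mathcal M(\mathbf h,\mathcal S)\|_{p_c'\to p_c}\lessapprox N^{2\gamma(p_c)}.\tag{7.1}$$
Summing over $\mathbf h$ gives the same bound for the eigenspace projector. By the $TT^*$ identity, this is Theorem 1.2 for $p=p_c$. For $p=\infty$, use Theorem 4.1(b), $A_{\mathbf h}\le N^n$ and Lemma 6.1. The case $p=2$ is trivial, and the other cases follow by Hölder's inequality.

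Now let $r\ge5$ and $p>p_c$. Put $D_{\mathbf h}=\prod_{\alpha>0}Nh_\alpha\ge1$. Theorem 4.1(b) and Proposition 6.4 give
$$\|\mathcal M(\mathbf h,\mathcal S)\|_{1\to\infty}\lesssim N^{d-2}D_{\mathbf h}^{-1}.$$
If $s_r\le N^{\delta_0-1}$, then (7.1) holds without loss. Otherwise $D_{\mathbf h}\ge N^{\delta_0}$, and after interpolation a power of $D_{\mathbf h}$ absorbs the loss. In both cases
$$\|\mathcal M(\mathbf h,\mathcal S)\|_{p'\to p}\lesssim N^{2\gamma(p)}D_{\mathbf h}^{-c}$$
for some $c=c(p)>0$. The sum of $D_{\mathbf h}^{-c}$ over $\mathbf h$ is bounded, so we may take $\varepsilon=0$.

It remains to prove optimality. Marshall [Ma, Theorem 1.1] shows that for $2\le p<\frac{2(d+r)}{d-r}$ there are joint eigenfunctions with arbitrarily large $\Lambda$ and
$$\|f\|_p\gtrsim\Lambda^{\frac{d-r}2(\frac12-\frac1p)}\|f\|_2.$$
This covers $p<p_c$.

For $p\ge p_c$, fix a closed cone with nonempty interior inside the open chamber. By the pigeonhole principle, there are arbitrarily large $N$ for which this cone contains $\gtrsim N^{r-2}$ points of $\mathcal S\cap(\rho+P^+)$. Let $f$ be the sum of the corresponding functions $Z_\lambda$. The dimensions $Z_\lambda(o)$ are $\approx N^{2n}$, so $\|f\|_2^2=f(o)\gtrsim N^{d-2}$. Since the $Z_\lambda$ are matrix coefficients, $|\nabla f|\lesssim Nf(o)$. Hence
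$$\|f\|_p\gtrsim N^{-d/p}f(o)\gtrsim N^{\gamma(p)}\|f\|_2.$$
This proves Theorem 1.2. □

## 8. The case of class functions

*Proof of Theorem 1.3.* Here $m=2$ and $a(H,\lambda)$ is a constant multiple of $\varpi(\lambda)$. Class functions are the $K$-invariant functions. By (3.1), $v=Jf$ is a trigonometric polynomial with spectrum in $\mathcal S$. Since $\|v\|_2\approx\|f\|_2$, we may assume $\|v\|_2=1$.

Averaging over the circles used in Lemma 3.2 gives $|f|\lesssim A\cdot(|v|*\Phi)$, where $\Phi(\theta)=N^r(1+N|\theta|)^{-L}$ and $L$ is arbitrary. Put
$$\tilde\chi_{\mathbf h}=\prod_{j=1}^r\phi\big((2s_j)^{-1}\sin\gamma_j(\theta)\big),$$
which equals $1$ on the support of $\chi_{\mathbf h}$. For finite $p\geq2$, Jensen's inequality, (3.4) and $|J|\le1/A$ give
$$\|f\|_p^p\lesssim\int_T|v|^pA^{p-2}\lesssim\sum_{\mathbf h}A_{\mathbf h}^{p-2}\int_T\tilde\chi_{\mathbf h}|v|^p.\tag{8.1}$$

Let $p_0=2d/(d-2)$, which is less than $q$. Fix $\mathbf h$, and let $v'$ be the part of $v$ with spectrum in one of the sets $\mathcal S'$ of Proposition 6.3. Schur's test on the Fourier coefficients of $\tilde\chi_{\mathbf h}$ gives $\int\tilde\chi_{\mathbf h}|v'|^2\lesssim\mathfrak c$. Combine this by Hölder's inequality first with Theorem 1.1, and then with $\|v'\|_\infty^2\le\#\mathcal S'$. We obtain
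$$A_{\mathbf h}^{p_0-2}\int\tilde\chi_{\mathbf h}|v'|^{p_0}\lessapprox\big(\mathfrak c^{\,n/2}A_{\mathbf h}\cdot\mathfrak c^{\,(n-1)/2}A_{\mathbf h}\big)^{2/(d-2)},$$
$$A_{\mathbf h}^{p_0-2}\int\tilde\chi_{\mathbf h}|v'|^{p_0}\lesssim\big(\mathfrak c^{\,n/2}A_{\mathbf h}\cdot\mathfrak c^{\,(n+r-2)/2}A_{\mathbf h}\,\#\mathcal S'\big)^{2/(d-2)}.$$
Since $X_{\mathbf h}\ge1$, Proposition 6.3 shows that one of the right sides is $\lessapprox1$. Thus $\|f\|_{p_0}\lessapprox1$. Interpolation with the case $p=\infty$ of Theorem 1.2 gives the first assertion.

Let $r\ge5$ and $p_0<p<\infty$. Then $A_{\mathbf h}\|v\|_\infty\lesssim N^{(d-2)/2}D_{\mathbf h}^{-1}$. So each term of (8.1) is at most a constant times
$$N^{p(d-2)/2-d}\,D_{\mathbf h}^{-(p-p_0)}$$
times the corresponding term for $p_0$. By Proposition 6.4, the term for $p_0$ is $O(1)$ unless $D_{\mathbf h}\ge N^{\delta_0}$, in which case it is $\lessapprox1$. The sum converges as in Section 7. The case $p=\infty$ is contained in Theorem 1.2. □

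## Appendix A. Large caps in rank at least five

The following is a classical consequence of the circle method. We include the short proof.

**Lemma A.1.** *If $r\ge5$, there is $\delta_0>0$ such that every ball of radius $R=N^{1-\delta_0}$ contains $O(R^{r-1}/N)$ points of $\mathcal S$.*

*Proof.* We may center the ball at a point $\lambda_0\in\mathcal S$. For a suitable bump function $\varphi\ge0$, the number of points is at most $\int_0^1|S(t)|\,dt$, where
$$S(t)=\sum_{\nu\in P}\varphi(\nu/R)\,e^{2\pi it(|\nu|^2+2\langle\lambda_0,\nu\rangle)}.$$
Write $t=j/k+y$, with $(j,k)=1$, $k\le R$ and $|y|\le1/(kR)$. Weyl's inequality (see [B2], and [Z1, §3] for integral quadratic forms) gives
$$|S(t)|\lesssim R^r\big(k(1+R^2|y|)\big)^{-r/2}.$$
Put $Q=N^{2\delta_0}$. The set where $k(1+R^2|y|)>Q$ contributes $O(R^{r-2}Q^{2-r/2})$, which is $O(R^{r-1}/N)$ because $r\ge5$.

On the remaining arcs, apply Poisson summation modulo $k$. For small $\delta_0$ the nonzero frequencies are negligible, since $N|y|\le N^{4\delta_0-1}$. The Gauss sum is $O(k^{r/2})$, and the phase of the remaining integral has gradient of size $N|y|$. Thus, up to a negligible term,
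$$|S(t)|\lesssim k^{-r/2}R^r(1+NR|y|)^{-2}.$$
These arcs contribute $O\big(R^{r-1}N^{-1}\sum_kk^{1-r/2}\big)=O(R^{r-1}/N)$. □

## References

[B1] J. Bourgain, *Eigenfunction bounds for the Laplacian on the n-torus*, Internat. Math. Res. Notices (1993), 61–66.

[B2] J. Bourgain, *Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I*, Geom. Funct. Anal. 3 (1993), 107–156.

[BD] J. Bourgain and C. Demeter, *The proof of the $\ell^2$ decoupling conjecture*, Ann. of Math. 182 (2015), 351–389.

[BR] J. Bourgain and Z. Rudnick, *Restriction of toral eigenfunctions to hypersurfaces and nodal sets*, Geom. Funct. Anal. 22 (2012), 878–937.

[BOP] T. Branson, G. Ólafsson and A. Pasquale, *The Paley–Wiener theorem and the local Huygens' principle for compact symmetric spaces*, arXiv:math/0411383.

[Ca] J. W. S. Cassels, *An Introduction to the Geometry of Numbers*, Springer, 1959.

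[GM] P. Germain and S. L. Rydin Myerson, *Bounds for spectral projectors on tori*, Forum Math. Sigma 10 (2022).

[HHH] P. Harris, J. Hou and X. Huang, *Higher rank spectral projector estimates and a Stein–Tomas restriction theorem*, arXiv:2610.29721.

[He] S. Helgason, *Differential Geometry, Lie Groups, and Symmetric Spaces*, Academic Press, 1978; *Groups and Geometric Analysis*, Academic Press, 1984.

[Ma] S. Marshall, *$L^p$ norms of higher rank eigenfunctions and bounds for spherical functions*, J. Eur. Math. Soc. 18 (2016); arXiv:1106.0534.

[OP] G. Ólafsson and A. Pasquale, *A Paley–Wiener theorem for the $\Theta$-spherical transform: the even multiplicity case*, arXiv preprint, 2003.

[SSS] A. Seeger, C. D. Sogge and E. M. Stein, *Regularity properties of Fourier integral operators*, Ann. of Math. 134 (1991), 231–251.

[So] C. D. Sogge, *Concerning the $L^p$ norm of spectral clusters for second-order elliptic operators on compact manifolds*, J. Funct. Anal. 77 (1988), 123–138.

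[Wo] T. Wolff, *An improved bound for Kakeya type maximal functions*, Rev. Mat. Iberoamericana 11 (1995), 651–674.

[Z1] Y. Zhang, *Schrödinger equations on compact globally symmetric spaces*, J. Geom. Anal. 31 (2021), 10778–10819.

[Z2] Y. Zhang, *On Fourier restriction type problems on compact Lie groups*, arXiv:2005.11451.

[ZZ] C. Zhang and Z. Zhu, *Restriction estimates for toral eigenfunctions and lattice points in spherical regions*, arXiv:2606.08650.
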